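\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}
\newcommand{\A}{{\bf A}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\fin}{\hfill $\blacksquare$\medskip}

\begin{document}
\title{\bf On Twisted Asai $L$-Functions for $GL_4\times GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields. We prove that the degree 32 $L$-function $As\times St$ of $GL_4(E)\times GL_2(F)$ is meromorphic, with finitely many poles. The cusp forms may have any level, but the form on $GL_2$ must have no discrete series component at a real place. This $L$-function is not on the Langlands--Shahidi list. The proof turns a Kuznetsov formula into a sum over pencils of matrices, for which base change on $GL_2$ supplies a summation formula.
\end{abstract}

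\section{Introduction}

The purpose of this paper is to continue an automorphic $L$ function which lies outside the Langlands--Shahidi list. Let $E/F$ be a quadratic extension of number fields. Let $\tau$ be a unitary cuspidal representation of $GL_n(\A_E)$, and $\pi$ one of $GL_2(\A_F)$. Let $As$ be the Asai representation, of dimension $n^2$, and $St$ the standard representation of $GL_2({\bf C})$. We study the Euler product $L^S(As\times St,\tau\times\pi,s)$, of degree $2n^2$.

Ginzburg and Hundley \cite{GH} represent the degree 32 $L$ function $Spin_{10}\times St$ by an integral in which the form on $GL_2$ enters through a small residual representation. Their $L$ function occurs in the constant term of an Eisenstein series on $E_7$. For $n\le 3$ ours also occurs in such a constant term, on a quasi-split $E_6$ when $n=3$; see \cite{Sh}. For $n=4$ the degree is again 32, but the diagram is that of affine $E_7$, so no reductive group is available. As far as we know, continuation for general cusp forms was open in this case. For a conditional approach to the related triple products see \cite{GGHL}.

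We bring in $\pi$ in a different way. At almost all places write $\pi_v=Ind(\mu_v,\nu_v)$, and put $\mu=\prod\mu_v$ and $\nu=\prod\nu_v$. These characters are not trivial on $F^*$. We consider the integral
\begin{equation}\label{intro}
\iint W_\Phi(g,h)\,\mu(\det g)\,\nu(\det h)\,|\det gh|^s\,dg\,dh ,
\end{equation}
where $W_\Phi$ is the Whittaker coefficient, in both variables, of an automorphic kernel on $GL_n(\A_E)$. Spectrally, \eqref{intro} is a product of two of Flicker's unfolded integrals \cite{Fl}. We show that it also equals a sum over pencils of $n\times n$ matrices. A pencil of size $k$ determines an \'etale algebra of degree $k$, and the passage from one expression to the other uses the base changes of $\pi$ to these algebras. This leads to the following result, which we prove in section 6.\medskip

\noindent{\bf Main Theorem:} {\sl Assume that no real component of $\pi$ is in the discrete series. Assume that $n\le 4$ or, more generally, that $\pi$ has a base change to every extension of $F$ of degree at most $n$. Then:\\
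1) $L^S(As\times St,\tau\times\pi,s)$ is meromorphic on ${\bf C}$ and has finitely many poles.\\
2) If every local component of $\pi$ is a principal series, the completed $L$ function satisfies the expected functional equation.}\medskip

Part 1) imposes no condition on $\tau$, and none on $\pi$ at the finite places. The theorem falls short of the full conjecture in three ways. It excludes discrete series at the real places, it does not locate the poles, and it gives the functional equation only under the hypothesis of 2).

The paper is arranged as follows. In section 2 we define \eqref{intro} and show that it is Eulerian for suitable data. In section 3 we introduce the sums over pencils, and the two operations which relate consecutive sizes. Section 4 constructs the local data, which allow arbitrary ramification and remove the singular pencils. Section 5 treats base change in degree four. Section 6 contains the proof of the theorem and a corollary.

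Several ideas come from earlier work. Replacing a Hecke character by the Satake parameters of a cusp form is the device of Ikeda \cite{Ik}. Our orbital integrals are a twisted form of those of Jacquet and Rallis \cite{JR} and of Liu \cite{Li}. Inductions through partial Fourier transforms appear in Jacquet \cite{J1} and in Zhang \cite{Zh}. Functional equations are studied through Petersson and Kuznetsov formulas in \cite{GZ} and \cite{Sa}, and Getz \cite{Ge} connects trace identities with non-solvable base change. The local data are built from Howe's vectors \cite{Ro}. Section 5 combines a theorem of Wang \cite{Wa} with the argument of Tunnell \cite{Tu}.

\section{A Global Integral}

Write $\A=\A_F$ and $E=F(\delta)$ with $\delta^2\in F$. Fix a nontrivial character $\psi$ of $F\backslash\A$, and put $\psi_E(p+\delta q)=\psi(q)$. We embed the positive reals in the ideles at the archimedean places. After a shift of $s$, we may assume that the central character of $\tau$ is trivial on them. For an adelic point $\eta$ of an affine variety, $\|\eta\|=\prod_v\max(1,|\eta_i|_v)$ denotes its height in a fixed closed embedding. The letter $r$ stands for positive exponents which do not depend on the test functions.

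Let $\omega$ be the central character of $\pi$. Fix a finite nonempty set $S_0$ of finite places, outside of which $\pi_v$ is an irreducible principal series $Ind(\mu_v,\nu_v)$. For $v\in S_0$ choose any $\mu_v,\nu_v$ with product $\omega_v$ such that $Ind(\mu_v,\nu_v)$ is irreducible and unitary. The exponents of all these characters are less than $1/2$ in absolute value. Put
$$\kappa_s(g,h)=\mu(\det g)\,\nu(\det h)\,|\det gh|^s .$$

Let $G_k$ be $GL_k$ over $E$, viewed as a group over $F$, and let $H_k$ be $GL_k$ over $F$. Let $N_k\subset G_k$ be the upper unipotent group, and put $N_k^0=N_k\cap H_k$. The character $\psi_N(u)=\psi_E(\sum u_{i,i+1})$ is trivial on $N^0_k(\A)$. Write $e=(0,\dots,0,1)$, and let $J$ be the antidiagonal permutation matrix.

Let $X_k$ be the variety of triples $(Y,x,y)$, where $Y\in G_k$ and $x,y$ are rows of length $k$ over $F$. The group $H_k^2$ acts by
$$(Y,x,y)(g,h)=(g^tYh,\ xg,\ yh).$$
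For a Schwartz function $\Phi$ on $X_k(\A)$ define
$$W_\Phi(g,h)=\int\limits_{(N_k(F)\backslash N_k(\A))^2}\ \sum_{\gamma\in G_k(F)}\Phi\big((u_1^t\gamma u_2,e,e)(g,h)\big)\,\psi_N^{-1}(u_1u_2)\,du_1du_2 ,$$
\begin{equation}\label{I}
I_k(\Phi,s)=\int\limits_{(N_k^0(\A)\backslash H_k(\A))^2}W_\Phi(g,h)\,\kappa_s(g,h)\,dg\,dh .
\end{equation}

Let $W^\gamma_\Phi$ be the contribution of one double coset $N_k(F)^t\gamma N_k(F)$. We claim that $\sum_\gamma\int|W^\gamma_\Phi\kappa_s|$ is finite for every $s$. By the Iwasawa decomposition it is enough to take $g=a$ and $h=a'$ diagonal. Then $\sum_\gamma|W_\Phi^\gamma|\ll\|a\|^r\|a'\|^r$, with rapid decay in the last entries of $a$ and $a'$. Now translate $\Phi$ by the simple root groups. This shows that $W_\Phi^\gamma$ vanishes unless each $a_i/a_{i+1}$ has bounded denominators. Differentiating, it gives rapid decay in $a_i/a_{i+1}$ at infinity. The same holds for $a'$. Finally, applying these bounds to $|\det Y|_E^{-\sigma}\Phi$ gains a factor $|\det aa'|^{2\sigma}$. For large $\sigma$ we are left with a product of convergent Tate integrals.

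We write $I_k^0(\Phi,s)$ for the part of \eqref{I} which comes from the open cell, that is, from the double cosets of diagonal matrices.

Now let $k=n$, and let $f_v\otimes\phi_v\otimes\phi'_v$ be local Schwartz functions on $X_n$, standard for almost all $v$. At infinity we assume that $\tau_v^\vee(f_v)$ has finite rank. An operator $T$ of finite rank on $\tau^\vee$ gives the element $\sum_i(T\varphi_i)(g^{-t})\overline{\varphi_i(h)}$ of $\tau\otimes\tau$, where $\varphi_i$ runs over an orthonormal basis. This identification is a product of local ones. Let $W_v(g,h)$ be the image of $\tau_v^\vee(f_v)$ in the Whittaker model of $\tau_v\otimes\tau_v$. Put
$$Z_v(s)=\int\limits_{(N_n^0(F_v)\backslash H_n(F_v))^2}W_v(g,h)\,\phi_v(eg)\,\phi'_v(eh)\,\kappa_s(g,h)\,dg\,dh,\qquad Z(s)=\prod_vZ_v(s).$$
These converge absolutely for $Re(s)$ large. Each $Z_v$ is a finite sum of products of two of Flicker's integrals, which at a split place are those of \cite{JPSS2}. For spherical data, \cite{Fl} gives
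\begin{equation}\label{unr}
Z_v(s)=L(As(\tau_v)\otimes\mu_v,s)\,L(As(\tau_v)\otimes\nu_v,s)=L(As\times St,\tau_v\times\pi_v,s),
\end{equation}
up to a monomial in $q_v^{-s}$ which equals one for almost all $v$.

For $\lambda>0$ put $\Phi^\lambda(Y,x,y)=\Phi(Y,\lambda x,y)$.\medskip

\noindent{\bf Theorem 1:} {\sl Let $S_1$ be a finite set of finite places at which $|\det|$ is constant on the support of $f_v$. Let $\alpha\in C_c^\infty({\bf R}_{>0})$. There is a Schwartz function $\Phi=f\otimes\phi\otimes\phi'$, with the given components at $S_1$, such that
\begin{equation}\label{kernel}
\sum_{\gamma\in G_n(F)}f(g^t\gamma h)=\alpha(|\det gh|_E^{1/2})\,k(g,h),
\end{equation}
where $k\in\tau\otimes\tau$ has Whittaker function $\prod W_v$. For $Re(s)$ large,
\begin{equation}\label{mellin}
\int_0^\infty\mu(\lambda)^n\,I_n(\Phi^\lambda,0)\,|\lambda|^{ns}\,d^*\lambda=Z(s)\int_0^\infty\alpha(|\lambda|^{-n})\,|\lambda|^{ns}\,d^*\lambda .
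\end{equation}}
{\sl Proof:} We use \cite{BLZZ}, Theorem 1.1 and its refinement in section 3 there. Fix a level, and a cuspidal representation which is not CAP. That theorem gives a multiplier of the Schwartz algebra with three properties. It does not change the action on the given representation. It makes every function map the $L^2$ space with the same central character into the near equivalence class of that representation. It involves only the archimedean places, and spherical Hecke operators outside any given finite set.

Apply this to $\tau^\vee$ and $\otimes f_v$, avoiding $S_1$. Then convolve with a function on the center outside $S_1$, chosen to kill all other central characters of this level which are trivial on ${\bf R}_{>0}$. Finally integrate over the central subgroup ${\bf R}_{>0}$, and call the result $f^1$. By strong multiplicity one, $\sum_\gamma f^1(g^t\gamma h)$ is a nonzero multiple of $k(g,h)$. Hence a multiple of $\alpha(|\det|_E^{1/2})f^1$ satisfies \eqref{kernel}. By the hypothesis on $S_1$, it has the required components there.

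For \eqref{mellin}, insert \eqref{kernel} in \eqref{I}, replace $g$ by $\lambda^{-1}g$, and integrate over $\lambda$ first.\fin

\section{A Summation Formula for Pencils}

Let $X'_k$ be the variety of triples $(Y,b,c)$, where $b,c$ are columns over $F$. The action is $(Y,b,c)(g,h)=(g^tYh,g^{-1}b,h^{-1}c)$. Functions $\Phi$ on $X_k$ and $\Phi'$ on $X'_k$ will always be related by
\begin{equation}\label{fourier}
\Phi(Y,x,y)=\iint\Phi'(Y,b,c)\,\psi(-xb-yc)\,db\,dc .
\end{equation}

A matrix $Y=Y_1+\delta Y_2$ determines the pencil spanned by $Y_1$ and $Y_2$. Put $B_1=(\bar YY^{-1})^t$ and $B_2=Y^{-1}\bar Y$. The action conjugates them by $g$ and by $h$. We call $Y$ {\sl separable} if $B_2$ has distinct eigenvalues. Define
$$D_1=\det(x;xB_1;\dots;xB_1^{k-1}),\qquad D_2=\det(y;yB_2;\dots;yB_2^{k-1}),$$
$$D'_1=\det(b,B_1b,\dots,B_1^{k-1}b),\qquad D'_2=\det(c,B_2c,\dots,B_2^{k-1}c).$$
A point of $X_k$ or $X_k'$ is {\sl cyclic} if its two determinants are invertible. Such a point has trivial stabilizer.

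Put $\rho=D_1/D_2$ on $X_k$, and $\rho=D_2'/D_1'$ on $X_k'$. Since $\bar B_i=B_i^{-1}$ and $\det B_1=\det B_2$, the function $\rho$ is defined over $F$. The action multiplies it by $\det g/\det h$. For a cyclic point $\xi$ define, locally or globally,
$$O_s(\Phi,\xi)=\mu(\rho(\xi))\int_{H_k^2}\Phi(\xi(g,h))\,\kappa_s(g,h)\,dg\,dh .$$
Because $\mu\nu$ is trivial on $F^*$, the global integral depends only on the rational orbit of $\xi$. Let $\Sigma_k(\Phi,s)$ be its sum over the cyclic orbits in $X_k(F)$. Define $\Sigma'_k(\Phi',s)$ in the same way. For $k=0$ our varieties are points, and $I_0^0$, $\Sigma_0$ and $\Sigma_0'$ all mean evaluation.

The next lemma shows, in particular, that these sums converge.\medskip

\noindent{\bf Lemma 2:} {\sl Let $k\ge 1$, and let $\Psi\ge0$ be a function on $X_k(\A)$ or $X'_k(\A)$. Suppose that $\Psi(\eta)\ll_C\|\eta\|^{-C}$ for every $C$, at the points where $B_2$ has a rational characteristic polynomial. Let $\Psi^\lambda$ be obtained by multiplying the first vector by $\lambda\ge1$. Then for every $C$,
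$$\sum_\xi\int\Psi^\lambda(\xi(g,h))\,|\mu(\rho(\xi))\,\kappa_s(g,h)|\,dg\,dh\ll_C\lambda^{-C}.$$}
{\sl Proof:} We treat $X_k$. Rewrite the expression as a sum over all cyclic rational points, with $g$ and $h$ in a fundamental domain contained in a Siegel set. Let $\eta=\xi(g,h)$, and let $T$ be the height of the point at which $\Psi$ is evaluated. Then $\|\eta\|\le T$.

The regular function $\Delta=N_{E/F}(D_1D_2/\det Y)$ is invariant, so $\Delta(\eta)\in F^*$. The product formula now gives $\lambda\ll T^r$ and $\|\Delta(\eta)^{-1}\|=\|\Delta(\eta)\|\ll T^r$. Hence the matrix which defines $D_1(\eta)$ has height $\ll T^r$ in $G_k(\A)$. This matrix lies in $G_k(F)g$, and $g$ lies in a Siegel set of $G_k$. Therefore $\|g\|\ll T^r$. Similarly $\|h\|\ll T^r$, and then $\|\xi\|\ll T^r$.

Since $|\mu(z)|^{\pm1}\le\|z\|^r$ for ideles $z$, the integrand is $\ll_C(\lambda\|\xi\|\|g\|\|h\|)^{-C}$. This proves the lemma. For $X_k'$ one uses $\Delta=N_{E/F}(D_1'D_2'\det Y)$.\fin

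Our first operation lowers the size by one. For columns $p,q$ over $E$ put
$$n(q)=\begin{pmatrix}I_k&q\\&1\end{pmatrix},\qquad [Y,t,p,q]=n(p)^t\begin{pmatrix}Y&\\&t\end{pmatrix}n(q).$$
Let $P\subset H_{k+1}$ be the stabilizer of $e$. Decompose the Haar measure of $H_{k+1}$ into the left Haar measure of $P$ and a measure $dg_1$, supported on the center times a compact set. We take $dg_1$ to be a product of local measures. For $\Phi$ on $X_{k+1}$ and $t\in E^*$ define
$$\Phi'_t(Y,b,c)=\int\Phi\big(([Y,t,p+\delta b,q+\delta c],e,e)(g_1,h_1)\big)\,\kappa_s(g_1,h_1)\,dp\,dq\,dg_1\,dh_1 ,$$
where now $p$ and $q$ run over $\A^k$. This is a product of local operators. Let $\Phi_t$ be given by \eqref{fourier}.\medskip

\noindent{\bf Lemma 3:} {\sl The function $\Phi'_t$ is Schwartz, and
$$I^0_{k+1}(\Phi,s)=\sum_{t\in E^*}I^0_k(\Phi_t,s+1).$$
The orbits with $yY^{-1}x^t\ne0$ contribute $\sum_{t\in E^*}\Sigma'_k(\Phi'_t,s)$ to $\Sigma_{k+1}(\Phi,s)$.}\\
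{\sl Proof:} For fixed $t$, the matrices $[Y,t,p,q]$ form the closed subvariety on which the last diagonal entry of the inverse is $t^{-1}$. Let $z_1,z_2$ be the central parts of $g_1,h_1$. The vector arguments of $\Phi$ bound $z_1$ and $z_2$. The inverse of the matrix argument bounds $(z_1z_2)^{-1}$. Thus $\Phi'_t$ is Schwartz.

For the first identity write $g=diag(g_0,1)g_1$ and $h=diag(h_0,1)h_1$. This introduces the factor $|\det g_0h_0|^{-1}$. Conjugate the last columns of $u_1$ and $u_2$ past $g_0$ and $h_0$. This gives the Jacobian $|\det g_0h_0|^2$, and the character $\psi(-eg_0b-eh_0c)$. The identity follows.

For the last assertion we need the equality
\begin{equation}\label{rho}
\rho([Y,t,\delta b,\delta c],e,e)=\rho(Y,b,c).
\end{equation}
Treat a matrix and its conjugate as independent variables, and act by $(n(-\delta b),n(-\delta c))$. This fixes $e$, $D_1$ and $D_2$. The two matrices become $diag(Y,t)$ and $[\bar Y,\bar t,-2\delta b,-2\delta c]$. The large matrix $B_2$ now has the small one as its upper left block, and its last row begins with $\beta=-2\delta t^{-1}b^t\bar Y$. Row reduction gives $D_2=\pm\det(\beta;\dots;\beta B_2^{k-1})$. Since $b^t\bar YB_2^i=(B_1^ib)^t\bar Y$, we obtain
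$$D_2=\pm(2\delta/t)^k\det\bar Y\cdot D_1' .$$
Transposing, $D_1$ is the same multiple of $D_2'$. This proves \eqref{rho}, and shows that cyclic points correspond to cyclic points.

Now move $x$ and $y$ to $e$, and unfold to $(P(F)\backslash H_{k+1}(\A))^2$. The condition $yY^{-1}x^t\neq0$ says that the upper left block is invertible, so the matrices to be summed are the $[Y,t,p+\delta b,q+\delta c]$. Combine the sums over $p$ and $q$ with the integrals over the unipotent radical of $P$. The Jacobian of $p,q$ cancels $|\det g_0h_0|^{-1}$, and what remains is $\sum_t\Sigma_k'(\Phi_t',s)$.\fin

Our second operation compares $\Sigma_k$ with $\Sigma'_k$. Let $Y$ be separable. Then
$$R=\{(g,h)\in Mat_k(F)^2:\ g^tY=Yh\}$$
is an \'etale algebra of degree $k$, and $R\otimes E$ is generated by $(B_1,B_2)$. Each of the four spaces of vectors is free of rank one over $R$. A point above $Y$ is cyclic exactly when its two vectors are generators. The stabilizer of $Y$ is $R^*$, where $\ell$ acts by $(x\ell,y\ell^{-1})$ and by $(\ell^{-1}b,\ell c)$.

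Choose generators $x_0,y_0$. Define $b_0,c_0$ by $x_0\ell b_0=y_0\ell c_0=Tr\,\ell$. For these vectors $D_1D_1'=D_2D_2'$, so $\rho(Y,x_0,y_0)=\rho(Y,b_0,c_0)$. At a place $v$, and for $a\in R_v^*$, put
$$\cK_v(a)=|a|^{1/2}\,O_{s+1}(\Phi_v,(Y,x_0a,y_0)),\qquad \cK'_v(a)=|a|^{1/2}\,O_{s}(\Phi'_v,(Y,b_0,ac_0)).$$

Let $\mu_R=\mu\circ N_{R/F}$ and $\nu_R=\nu\circ N_{R/F}$. By \cite{JL}, sections 3, 5 and 6, the Kirillov model of $Ind(\mu_R,\nu_R)$ with respect to $\psi\circ Tr$ consists of the functions
$$a\mapsto|a|^{1/2}\mu_R(a)\int_{R_v^*}\phi(a\ell,\ell^{-1})\,\mu_R\nu_R^{-1}(\ell)\,d^*\ell,\qquad\phi\in{\cal S}(R_v^2).$$
The element $w_0=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$ acts on $\phi$ by the Fourier transform, followed by the interchange of the two variables. Denote its action on the Kirillov model by $\cH$.

In our orbital integrals, integrate over the stabilizer of $Y$ first. Under \eqref{fourier}, translation by $(g,h)$ produces the factor $|\det gh|$, which accounts for the shift in $s$. We find that
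\begin{equation}\label{hankel}
\cK'_v=\cH\cK_v .
\end{equation}
Here we have suppressed the ratio between the measures on $F_v^{2k}$ and $R_v^2$. Its product over all places is one.

Let $\pi_R$ be the representation of $GL_2(\A_R)$ defined, at every place, by restricting the local Langlands parameter of $\pi$. We say that $\pi$ {\sl has a base change} to $R$ if $\pi_R$ is automorphic. Let $\cH_\pi$ be the action of $w_0$ on the Kirillov model of $\pi_{R,v}$. This model contains $C_c^\infty(R_v^*)$. For $v\notin S_0$ we have $\cH_\pi=\cH$.\medskip

\noindent{\bf Lemma 4:} {\sl Assume that $\pi_R$ is automorphic, and that $\Phi$ factors at the places of a finite set $S_1\supset S_0$ of finite places. Assume that $\cK_v$ has compact support for all $v\in S_0$, and that $\cH_\pi\cK_v$ has compact support for some $v\in S_1$. In the part of $\Sigma'_k(\Phi',s)$ above $Y$, replace $\cH\cK_v$ by $\cH_\pi\cK_v$ for each $v\in S_0$. If the result converges absolutely, it equals the part of $\Sigma_k(\Phi,s+1)$ above $Y$.}\\
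{\sl Proof:} Carry out the whole integration at $S_1$. At the other places, integrate over the stabilizer and keep the remaining variables fixed. This defines a smooth vector of $\pi_R$, with Whittaker function $W$.

Over each field factor of $R$, the generic automorphic representation $\pi_R$ is either cuspidal or an irreducible principal series. In both cases $W$ is the Whittaker coefficient of an automorphic form $\varphi$. A compactly supported Kirillov function has image zero in the Jacquet module of each factor. So the constant terms of $\varphi$ vanish at $1$ and at $w_0$. The equality $\varphi(1)=\varphi(w_0)$ therefore reads
$$\sum_{a\in R^*}W(diag(a,1))=\sum_{a\in R^*}W(diag(a,1)w_0).$$
Integrate this over the remaining variables, and use \eqref{hankel}.\fin

We shall also need a local remark.

\begin{itemize}
\item[$(*)$] Fix a compact set of cyclic points. Suppose that it contains $(Y,x_0,y_0)$ and meets the orbit of $(Y,x_0a,y_0)$. Then the matrices of $a$ and $a^{-1}$ are bounded in terms of the compact set alone.
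\end{itemize}

Indeed, the invariants $yB_2^iY^{-1}x^t$ bound $a$, and $\Delta$ bounds its norm from below. The same holds on $X'_k$, using the invariants $b^tYB_2^ic$.

\section{The Local Data}

In the next two statements $v$ is a finite place, with ring of integers $\cO$ and uniformizer $\varpi$. Starting from a function $\Phi_n$ on $X_n(F_v)$, repeated use of the operator of Lemma 3 gives functions $\Phi_k'$ and $\Phi_k$ for $k<n$. They depend on parameters $t=(t_{k+1},\dots,t_n)$.\medskip

\noindent{\bf Proposition 5:} {\sl For arbitrary $\tau_v$ and $\pi_v$ there is $\Phi_n=f\otimes\phi\otimes\phi$, with $|\det|$ constant on the support of $f$, such that for a suitable choice of the measures $dg_1$:\\
a) $Z_v(s)$ is a nonzero constant.\\
b) $I_n=I_n^0$ for every global function with component $\Phi_n$ at $v$.\\
c) For $1\le k\le n$, the support of $\Phi_k$ is a compact set of cyclic points at which $yY^{-1}x^t$ is invertible.\\
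d) For $1\le k<n$, the supports of $\Phi_k$ and $\Phi'_k$ are compact sets of cyclic points with $Y$ separable. For every such $Y$ we have $\cH_\pi\cK_v=\cH\cK_v$.}\\
{\sl Proof:} We first choose a matrix. Let $z$ have entries $z_{ij}=u_{n+1-i-j}$. Here $u_0,\dots,u_{n-1}\in\cO_E$, the element $u_0$ is a unit, and $u_l=0$ for $l<0$. Let $z_k$ be the upper left $k\times k$ block, and put $M_k(u)=\det z_k$.

Give $u_l$ the weight $l$. Then $M_k$ is homogeneous in both degree and weight, and it contains the term $\pm u_{n-k}^k$. So each of its irreducible factors contains a pure power of $u_{n-k}$, and has weight equal to $n-k$ times its degree. Hence the $M_k$ are pairwise coprime. For $1<k<n$, put $u_{n-k\pm1}=1$, and put all other variables except $u_{n-k}$ equal to zero. We get the characteristic polynomial of a tridiagonal matrix, and it has simple roots. Thus $M_k$ is square free for $k<n$.

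The determinant of the pencil of $z_k$ is the restriction of $M_k$ to a line. It follows that for generic $u$ every $z_k$ is invertible, and $z_k$ is separable for $k<n$. Moreover every $(z_k,e,e)$ is cyclic. Otherwise $B_2$ would have an eigenvector with last entry zero, and this would give a common zero of $M_k$ and $M_{k-1}$ on that line. Fix such a $z$.

Let $m$ be large. Choose $\beta_0\in F_v^*$ so that $\psi_E(\beta_0\,\cdot)$ has conductor $\cO_E$. This is possible because $\cO_E$ is generated over $\cO$ by one element. Put $\beta=\beta_0\varpi^{-2m}$, and
$$d=diag(\beta^{n-1},\dots,\beta,1),\qquad K=d\,(1+\varpi^mMat_n(\cO_E))\,d^{-1},\qquad\chi(l)=\psi_E\big(\textstyle\sum l_{i,i+1}\big).$$
Then $\chi$ is a character of $K$, trivial on the groups $K_k=K\cap H_k(F_v)$. By \cite{Ro}, and by \cite{Va} for residue characteristic two, the $\chi$-eigenspace of $K$ in $\tau_v$ is a line when $m$ is large. The Whittaker functional is nonzero on this line.

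Let $f$ be supported on $K^td^{-1}zd^{-1}K$, with
$$f(l_1^t\,d^{-1}zd^{-1}\,l_2)=\chi(l_1)\chi(l_2).$$
This is well defined, because $z$ conjugates the lower shift matrix into its transpose. Let $\phi$ be the characteristic function of $eK_n$. The support of $f$ consists of the matrices $d^{-1}z'd^{-1}$ with $z'\equiv z$ mod $\varpi^m$. For large $m$, all these $z'$ lie in a fixed compact set on which the above properties of $z$ hold.

For a row $y$ of length $k$ over $F_v$, a comparison of lattices gives
\begin{equation}\label{howe}
\psi_E(yq)=\chi(n(q))\ \hbox{ for all }n(q)\in K\quad\Longleftrightarrow\quad y\in eK_k .
\end{equation}
Suppose that a function transforms by $\psi_N$ on the left and by $\chi$ on the right. Apply \eqref{howe} for $k=n-1,\dots,1$. We see that if the function is nonzero at $g\in H_n(F_v)$, and $\phi(eg)\ne0$, then $g\in N_n^0K_n$.

This applies in both variables to $W_v$, and to every $W^\gamma_\Phi$. So the integration at $v$ reduces to evaluation at the identity. The operator $\tau_v^\vee(f)$ has rank one, and its tensor is the square of the above line. Hence $W_v(1,1)\neq0$, which is a). Since $f$ is supported on the open cell, b) follows as well.

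Next let $U_k\subset N_n$ be the unipotent radical of type $(k,1,\dots,1)$. Put
$$\psi_y(u)=\psi_E\Big(\sum_{i\le k}y_iu_{i,k+1}+\sum_{i>k}u_{i,i+1}\Big).$$
We claim that for $k<n$, the function $\Phi_k(Y,x,y)$ is a constant multiple of
\begin{equation}\label{stage}
\int_{U_k^2}f(u_1^t\,diag(Y,t)\,u_2)\,\psi_x^{-1}(u_1)\,\psi_y^{-1}(u_2)\,du_1\,du_2 .
\end{equation}
Like $\Phi_n$, this function is invariant under $K_k^2$. By \eqref{howe} it is supported on $x,y\in eK_k$. Choose $dg_1$ so that its part above $eK_k$ is a Haar measure on $K_k$. Then in the next step the integration over $g_1$ and $h_1$ contributes only a constant. The claim follows by downward induction.

Consequently the support of $\Phi_k$ is compact, and it lies in the orbits of the points
\begin{equation}\label{supp1}
(z'_k,\ \beta^{n-k}e,\ \beta^{n-k}e).
\end{equation}
The support of $\Phi'_k$ is also compact, and it lies in the orbits of the points
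\begin{equation}\label{supp2}
(z'_k,\ \beta^{k+1-n}b,\ \beta^{k+1-n}c),\qquad\hbox{where }\ z'_{k+1}=[z'_k,*,p+\delta b,q+\delta c].
\end{equation}
By the proof of \eqref{rho} these points are cyclic. We have proved c) and the first part of d).

It remains to compare $\cH$ with $\cH_\pi$. The assertion does not depend on the representative $Y$ or on the generators, so take $Y=z'_k$ and $x_0=y_0=e$. Write $R_v=\prod R_w$, a product of fields. Suppose that $\cK_v(a)\ne0$ and $\cK'_v(a')\ne0$. By \eqref{supp1}, \eqref{supp2} and $(*)$,
\begin{equation}\label{large}
|a_wa'_w|_w\gg|\beta|_w^2\quad\hbox{for every }w,
\end{equation}
with a constant independent of $m$.

Decompose $\cK_v$ under the characters $\prod\chi_w$ of the units of $R_v$. Only finitely many fields $R_w$ can occur. The representations $\pi_{R,w}$ and $Ind(\mu_R,\nu_R)_w$ have the same central character. So by \cite{JL}, Proposition 3.8, their local factors agree after twisting by any character whose conductor exceeds some $C_0$. Thus $\cH$ and $\cH_\pi$ agree on the components for which every $\chi_w$ has conductor greater than $C_0$.

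Now suppose that some $\chi_w$ has conductor at most $C_0$. On this component, $\cH$ carries functions supported on $|a_w|\ge T$ to functions supported on $|a'_w|\le C_1/T$, with $C_1$ fixed. For large $m$, \eqref{hankel} and \eqref{large} therefore force this component to vanish. This proves d).\fin

The full matrix $z$ is not separable when $n>1$. To remove the singular pencils of size $n$ we use one more place.\medskip

\noindent{\bf Lemma 6:} {\sl Suppose that $v$ splits in $E$, and that $\tau_v$, $\mu_v$ and $\nu_v$ are unramified. There is $f\otimes\phi\otimes\phi$ such that $Z_v$ is a nonzero rational function of $q_v^{-s}$, and the support of $f$ consists of separable matrices with the same $|\det|$.}\\
{\sl Proof:} Here $G_n(F_v)=H_n(F_v)^2$ and $\tau_v=\tau_1\otimes\tau_2$. Translating by a diagonal matrix, we may assume that $\psi_E$ has conductor $\varpi\cO_E$. Let $I$ be the lower triangular Iwahori subgroup, and let $a=diag(\varpi^{n-1},\dots,\varpi,1)$. For $j\ge1$, let $f$ be the characteristic function of $JIa^jI\times JI$. Let $\phi$ be that of $e+\varpi\cO^n$.

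On the support of $f$, the first component of $B_2$ lies in $Ia^{-j}I$. Its $i$-th power lies in $Ia^{-ij}I$. Hence its eigenvalues have the same valuations as those of $a^{-j}$, and they are distinct.

In $Z_v$ we may take $g$ and $h$ in $H_{n-1}$. An $I$-fixed Whittaker function vanishes at $\varpi^\lambda w$ unless $\lambda$ is dominant, with $\langle\lambda,\alpha\rangle>0$ for each simple root $\alpha$ such that $w^{-1}\alpha<0$. Here $\lambda_n=0$. It follows that $Z_v$ is a power series in $q_v^{-s}$, whose constant term is a nonzero multiple of $W_v(1,1)$. It is rational by \cite{JPSS2}.

Let $\xi_i\in(\tau_i^\vee)^I$ represent the Whittaker functional with respect to the inner product. This vector is nonzero, as one sees from the Jacquet integral of the $I$-fixed function supported on the open cell. Up to a nonzero constant,
$$W_v(1,1)=\langle T^j\xi_1,\xi_1\rangle\,\langle\xi_2,\xi_2\rangle ,$$
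where $T$ is the operator of $IaI$. This expression is nonzero at $j=0$, and $T$ is invertible. By the Cayley--Hamilton theorem it is nonzero for some $j\ge1$.\fin

We now return to the global setting and combine the two operations of section 3.\medskip

\noindent{\bf Theorem 7:} {\sl Assume that $\pi$ has a base change to every extension of degree less than $n$. Let $\Phi$ be a Schwartz function on $X_n(\A)$ whose components at $S_0$ are those of Proposition 5. Then $I_n(\Phi,s)=\Sigma_n(\Phi,s)$.}\\
{\sl Proof:} By b) we may replace $I_n$ by $I_n^0$. We prove by induction on $k$ that $I_k^0=\Sigma_k$, for all $s$ and all functions with components $\Phi_k$ at $S_0$. For $k=0$ this holds by definition. For $k<n$ we have
$$I^0_{k+1}(\Phi,s)=\sum_tI^0_k(\Phi_t,s+1)=\sum_t\Sigma_k(\Phi_t,s+1)=\sum_t\Sigma'_k(\Phi'_t,s)=\Sigma_{k+1}(\Phi,s).$$
The first equality is Lemma 3, and the second is the induction hypothesis. For the third, d) shows that only separable matrices contribute to either side, and that Lemma 4 applies with no factor changed. The fourth follows from Lemma 3 and c).\fin

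\section{Base Change in Degree Four}

Base change for $GL_2$, compatible with the local correspondence at every place, is known in three situations. These are cyclic extensions \cite{La}, all cubic extensions \cite{JPSS1}, and quartic extensions whose Galois closure has group $A_4$ (\cite{Wa}, section 3). See also section 2 of \cite{Wa} for the local compatibility. One case remains.\medskip

\noindent{\bf Lemma 8:} {\sl Every cuspidal $\pi$ has a base change to every extension of degree at most four.}\\
{\sl Proof:} Let $R/F$ be quartic, with Galois closure $M$ and group $S_4$. Let $F_2$ and $F_3$ be the quadratic subfield and a cubic subfield of $M$. Since $M/F$ is solvable and Galois, $\pi_M$ is automorphic.

Suppose first that $\pi_M$ is not cuspidal. Then either $\pi$ is dihedral, or $Ad\,\pi_{F_2}$ is invariant under a cubic twist. By \cite{KS}, section 3.3, $\pi$ then comes from a dihedral, tetrahedral or octahedral representation of the Weil group. So $\pi_R$ is automorphic by \cite{JL}, \cite{La} and \cite{Tu}.

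Now suppose that $\pi_M$ is cuspidal. By the $A_4$ case, $\pi_{RF_2}$ is automorphic and cuspidal. It is invariant under $Gal(RF_2/R)$, so it descends to some $\pi'$ over $R$. The extension $RF_3/F_3$ is a tower of quadratic extensions, so $\pi_{RF_3}$ is automorphic. So is the cubic base change $\pi'_{RF_3}$.

These last two representations have the same cuspidal base change to $M$. Hence they agree, after we twist $\pi'$ by the character of $RF_2/R$ if necessary. Every element of $Gal(M/R)=S_3$ fixes either $RF_2$ or a conjugate of $RF_3$. Therefore the local parameters of $\pi'$ and $\pi_R$ have the same trace on every element of every local Weil group. They also have the same monodromy, since they agree over $RF_2$. Thus $\pi_R=\pi'$.\fin

\section{The Main Theorem}

Let $S$ be a finite set of places of $F$. We require it to contain the archimedean places, the places at which $E$, $\tau$ or $\pi$ is ramified, and at least one finite place. Completed $L$ functions and $\epsilon$ factors are defined through the local Langlands correspondence.\medskip

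\noindent{\bf Main Theorem:} {\sl Let $\tau$ and $\pi$ be unitary cuspidal representations of $GL_n(\A_E)$ and $GL_2(\A_F)$. Assume that no real component of $\pi$ is in the discrete series. Assume that $n\le4$ or, more generally, that $\pi$ has a base change to every extension of $F$ of degree at most $n$. Then:\\
1) $L^S(As\times St,\tau\times\pi,s)$ is meromorphic on ${\bf C}$ and has finitely many poles.\\
2) If every local component of $\pi$ is a principal series, then}
$$L(As\times St,\tau\times\pi,s)=\epsilon(As\times St,\tau\times\pi,s)\,L(As\times St,\tau^\vee\times\pi^\vee,1-s).$$
{\sl Proof:} By Lemma 8, the base changes exist in both cases. Let $S_0$ be the set of finite places in $S$. For part 1) take $(\mu_v,\nu_v)=(1,\omega_v)$ at $S_0$. For a function $\Phi$ on $X_n$ put
$$\Phi^*(Y,x,y)=\Phi'(Y^{-t},x^t,y^t).$$
Choose two places $v_1,v_2\notin S$ which split in $E$, and let $S_1=S_0\cup\{v_1,v_2\}$. Fix $s_0\in{\bf C}$. We use the following local data.
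\begin{itemize}
\item At $S_0$ we use Proposition 5, and at $v_1$ we use Lemma 6.
\item At $v_2$ we let $\Phi^*_{v_2}$ be the function of Proposition 5 for $\tau^\vee$, $\pi^\vee$, $\mu^{-1}$, $\nu^{-1}$ and $\psi^{-1}$. Then the support of $\Phi'_{v_2}$ is a compact set of cyclic points. By the local functional equation of \cite{JPSS2}, $Z_{v_2}$ is a nonzero rational function of $q_{v_2}^{-s}$.
\item At the other finite places we use spherical data.
\item At an archimedean place, some finite sum of local integrals is meromorphic and has no zero at $s_0$; see \cite{J2} and section 3 of \cite{BP}. By the Casselman--Wallach theorem, every finite sum of tensors of smooth vectors comes from a Schwartz function $f_v$. Allowing finite sums, we may therefore assume that $Z_v$ is meromorphic and has no zero at $s_0$.
\end{itemize}

Let $\Phi$ be given by Theorem 1. By Theorem 7, $I_n(\Phi^\lambda,0)=\Sigma_n(\Phi^\lambda,0)$. This decays faster than any power of $\lambda$ at infinity, by Lemma 2. It does the same at zero, by Lemma 9 below. Hence the left side of \eqref{mellin} is entire. As $\alpha$ is arbitrary, $Z(s)$ is entire.

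By \eqref{unr}, the partial $L$ function is meromorphic. It can have a pole at $s_0$ only if $s_0$ is a zero of $Z_{v_1}/L_{v_1}$ or of $Z_{v_2}/L_{v_2}$, where $L_v$ denotes the local factor. These two rational functions do not depend on $s_0$. Repeat the argument with a second pair of places, so that the four residue characteristics are distinct. Nonzero rational functions of $p^{-s}$ and of $l^{-s}$, for distinct primes $p$ and $l$, have finitely many common zeros. This proves 1).

For 2), take $\mu_v,\nu_v$ to be the inducing characters of $\pi_v$ at $S_0$ as well, and choose the data as before. Because of $v_1$, only separable matrices contribute to the sums of size $n$. Lemma 4 applies to each of them. So
$$I_n(\Phi,1/2)=\Sigma_n(\Phi,1/2)=\Sigma'_n(\Phi',-1/2).$$
The map $(Y,b,c)\mapsto(Y^{-t},b^t,c^t)$ inverts $\rho$, and it replaces $(g,h)$ by $(g^{-t},h^{-t})$. The last sum is therefore $\Sigma_n(\Phi^*,1/2)$, formed with $\mu^{-1}$ and $\nu^{-1}$. Apply Theorem 7 to the dual data, with $\{v_2\}$ in place of $S_0$. We obtain
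\begin{equation}\label{dual}
I_n(\Phi,1/2)=I_n(\Phi^*,1/2),
\end{equation}
where the right side is formed with $\mu^{-1}$, $\nu^{-1}$ and $\psi^{-1}$.

By \eqref{kernel}, the kernel attached to $\Phi^*$ is $\alpha(|\det gh|_E^{-1/2})\,k(g^{-t},h^{-t})$. Let $Z^*$ be the corresponding Euler product. It is formed with $W_v(Jg^{-t},Jh^{-t})$ and the Fourier transforms of $\phi_v$ and $\phi'_v$. Let $\Theta$ and $\Theta^*$ be the inverse Mellin transforms of $Z(s+1/2)$ and $Z^*(s+1/2)$. Both decay rapidly at infinity. Since \eqref{dual} holds for every $\alpha$, we have $\Theta(y)=\Theta^*(1/y)$. Therefore $Z(s)=Z^*(1-s)$.

Finally we use the local functional equations of \cite{JPSS2}, \cite{J2} and \cite{BP}. They say that $Z_v^*(1-s)/Z_v(s)$ is the product of the Artin $\gamma$ factors of $As(\tau_v)\otimes\mu_v$ and $As(\tau_v)\otimes\nu_v$, times an elementary factor. That factor is made of Langlands constants, and of values at fixed rational elements of $|\cdot|_v^{s-1/2}$, of the central character of $\tau_v$, and of $\mu_v\nu_v=\omega_v$. Its product over all places is one. This proves 2).\fin

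One estimate was postponed.\medskip

\noindent{\bf Lemma 9:} {\sl For the function $\Phi$ used in part 1), and for every $C$, we have $\Sigma_n(\Phi^\lambda,0)\ll_C\lambda^C$ as $\lambda\to0$.}\\
{\sl Proof:} Only separable $Y$ contribute. We apply Lemma 4 to each of them, using $v_2$ for its second support condition. We must bound the modified factors $\cH_\pi\cK_v$ at $v\in S_0$, uniformly in $Y$. Let $D(Y)\in F^*$ be the norm of the discriminant of the characteristic polynomial of $B_2$. Below, $C_2$ denotes constants which do not depend on $Y$.

If $\cK_v\ne0$, we may change the local representative and the generators so that $(Y,x_0,y_0)$ lies in the support of $\Phi_v$. This support is a fixed compact set of cyclic points. Hence $b_0$, $c_0$ and $\cK_v$ are bounded. By $(*)$, the function $\cK_v$ is supported where all $|a_w|^{\pm1}\le C_2$.

The order of integral matrices in $R_v$ has index at most $C_2|D(Y)|_v^{-C_2}$ in the maximal order. So $\cK_v$ is invariant under a principal congruence subgroup of the units whose index satisfies a bound of the same form. So does the ratio of measures suppressed in \eqref{hankel}.

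The operator $\cH_\pi$ is unitary on $L^2(R_v^*)$. It preserves the level of invariance under the units, up to the conductor of $\omega_v$. Also, the conductor of a twist of $\pi_{R,w}$ by $\chi_w$ is at most a constant plus twice the conductor of $\chi_w$. It follows that
$$|\cH_\pi\cK_v|\le C_2|D(Y)|_v^{-C_2},\qquad |a_w|\le C_2|D(Y)|_v^{-C_2}\ \hbox{ on the support of }\cH_\pi\cK_v .$$
Moreover $|a|^{-1/2}$ is bounded by a constant times a negative power of $|D(Y)\,\Delta(Y,b_0,ac_0)|_v$.

Define $\Psi_v(Y,b,c)$ to be $C_2(1+|D\Delta|_v^{-C_2})$ at those cyclic points for which $Y$ is separable and lies in a fixed compact open set, and $|b|,|c|\le C_2|D(Y)|_v^{-C_2}$. Let it be zero elsewhere. The bounds above show that the modified local factor is dominated by the orbital integral of $\Psi_v$.

Let $\Psi$ be the product of these functions with the absolute value of the component of $\Phi'$ outside $S_0$. Replacing $\Phi$ by $\Phi^\lambda$ replaces $\Phi'(Y,b,c)$ by $|\lambda|^{-n}\Phi'(Y,b/\lambda,c)$. So $\Psi$ is evaluated only at points $\eta$ obtained from the orbit of a rational point by enlarging $b$ at infinity. Set $\Psi$ equal to zero elsewhere. At such a point the product formula gives
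$$\prod_{v\in S_0}\max(1,|D|_v^{-1})\ll\|Y\|^r,\qquad\prod_{v\in S_0}\max(1,|\Delta|_v^{-1})\ll\|\eta\|^r .$$
Since $Y$ is bounded at $S_0$, the first estimate shows that $\|\eta\|$ is at most a fixed power of its part outside $S_0$. Hence $\Psi(\eta)\ll_C\|\eta\|^{-C}$ for every $C$. Lemma 2, applied on $X'_n$ with $1/\lambda$ in place of $\lambda$, now gives both the absolute convergence required in Lemma 4 and the stated bound.\fin

We end with two further $L$ functions which the theorem continues.\medskip

\noindent{\bf Corollary 10:} {\sl Let $\pi$ have no discrete series component at a real place. Then the following partial $L$ functions are meromorphic on ${\bf C}$.\\
1) $L^S(Sym^2\times St,\sigma\times\pi,s)$, of degree 20, for every cuspidal $\sigma$ on $GL_4(\A_F)$.\\
2) $L^S(As_{K/F}\times St,\sigma\times\pi,s)$, of degree 32, for every cuspidal $\sigma$ on $GL_2(\A_K)$. Here $K/F$ is a quartic extension with a quadratic subfield, and $As_{K/F}$ is the tensor induction.}\\
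{\sl Proof:} For 1), choose $E$ so that $\sigma_E$ is cuspidal, and let $\chi_E$ be the character of $E/F$. Then $As(\sigma_E)=Sym^2\sigma\oplus(\wedge^2\sigma\otimes\chi_E)$. By \cite{Ki}, the second summand contributes a Rankin--Selberg $L$ function.

For 2), let $E$ be the quadratic subfield. By \cite{Ra2}, $As_{K/E}(\sigma)$ is an isobaric sum of cuspidal representations $\tau_i$, of total rank four. Our $L$ function is the product of the $L^S(As\times St,\tau_i\times\pi,s)$, and of the triple products over $E$ of $\tau_i$, the conjugate of $\tau_j$, and $\pi_E$, for $i<j$. In each triple product one of $\tau_i,\tau_j$ has rank at most two. By \cite{Ra1}, it is therefore a Rankin--Selberg $L$ function.\fin

\end{document}
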